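\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathbf A}
\newcommand{\Pj}{\mathbf P}
\newcommand{\F}{\mathbf F}
\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\cX}{\mathscr X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\red}{\operatorname{red}}

\title{Auxiliary slicing and a Bertini theorem at all primes for forms with bounded coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
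\maketitle

\begin{abstract}
Let $\cX\subseteq\Pj^n_\Z$ be quasiprojective and smooth over $\Z$, and let $f$ be a form of degree $d$ whose coefficients are drawn independently from a fixed finite set of integers. Consider a condition on jets whose codimension exceeds $\dim\cX$. We prove that the probability that $f$ avoids it at every closed point, in all characteristics in which the coefficients are nonconstant, is an explicit Euler product up to $O(d^{-1/40})$. In particular, a plane curve with coefficients $\pm1$ is stable over $\Z[1/2]$ with limiting probability $75\zeta(4)^2/(56\zeta(2)\zeta(3))$. The results are unconditional. The proof uses slices produced by Siegel's lemma, anticoncentration of jets on hypersurfaces, and a triangular Taylor tower at cyclotomic points.
\end{abstract}

\section{Introduction}

Fix $n\ge1$ and a probability measure $\nu$ on $\Z$ whose support is finite and has at least two elements. Let $\gamma$ be the greatest common divisor of the differences of these elements. We study the form
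\[
 f=\sum_{|\omega|=d}\xi_\omega x^\omega\in\Z[x_0,\ldots,x_n],
\]
with independent coefficients of law $\nu$, and its zero scheme $H_f$, as $d\to\infty$. Browning and Sawin \cite{BS} call this the large degree model. Let $R_0$ be $\Z$ or a prime field $\F_p$. Let $\cX\subseteq\Pj^n_{R_0}$ be a nonempty locally closed subscheme, smooth over $R_0$ of relative dimension $r\ge1$. Put $\delta=\dim\cX$, so that $\delta=r+1$ or $\delta=r$, respectively. Since $f$ is not random modulo a prime divisor of $\gamma$, we assume that $\cX$ has no point of such a characteristic. For a closed point $x$, write $q_x=\#\kappa(x)$.

For $m\ge1$, let $J^m\to\cX$ be the vector bundle of $m$-jets of functions relative to $R_0$. Its rank is $N_m=\binom{r+m}{m}$, and its fiber at $a\in\cX(k)$ is the algebra $\cO_{\cX_k,a}/\fm_a^{m+1}$. A \emph{Taylor condition of codimension $c$} is a closed subset $Z\subseteq J^m$ whose geometric fibers have codimension at least $c$ and are stable under multiplication by units. A closed point $x$ is \emph{bad} if the jet at $x$ of a local equation of $f$ lies in $Z$. Put
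\[
 \mu_x=\#Z_x(\kappa(x))/q_x^{N_m}.
\]
A \emph{vertex} is a point with only one nonzero homogeneous coordinate, and $\cX^\circ\subseteq\cX$ is the complement of the vertices. The jets at vertices involve only the \emph{vertex coefficients} $\xi_\omega$ with $\max_i\omega_i\ge d-m$. Hence the probability $v_Z$ that no vertex is bad is independent of $d>2m$. For coefficients $\pm1$ one has $v_Z=1$.

The problem is whether the local probabilities determine the global one, that is, whether
\begin{equation}\label{eq:problem}
 \lim_{d\to\infty}\Prob(\text{no closed point of $\cX$ is bad})
 =v_Z\prod_{x\in\cX^\circ\text{ closed}}(1-\mu_x).
\end{equation}
For uniform coefficients over a finite field, Poonen's theorem \cite{Poonen04} is the basic case. Over $\Z$, product formulas of this kind come from the geometric sieve of Ekedahl \cite{Ekedahl,Poonen03,Bhargava}, which requires the range of the coefficients to be large in terms of $d$. For sign coefficients, Ono and Swaminathan \cite{OS} proved the conjecture of Browning and Sawin that the generic fiber of $H_f$ is almost always smooth. They reduce modulo one prime. Formula \eqref{eq:problem} involves all primes at once, including primes larger than the total number of forms, modulo which $f$ cannot be equidistributed.

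\begin{theorem}[Bertini theorem at all primes]\label{thm:main}
Let $Z$ be a Taylor condition of codimension $\delta+1$. Then
\[
 \Prob(\text{no closed point of $\cX$ is bad})
 =v_Z\prod_{x\in\cX^\circ\text{ closed}}(1-\mu_x)+O(d^{-1/40}).
\]
The infinite product converges to a positive number. The implied constant depends only on $\nu$, on the embedding of $\cX$, and on $Z$.
\end{theorem}

A singular point of a fiber $H_f\cap\cX_p$ means a point of $\cX_p$ where the first jet of $f$ vanishes. It is an \emph{ordinary double point} if the quadratic part $Q$ of $f$ there is nonsingular, in the sense that $Q$ and $dQ$ have no common nonzero geometric zero. Let $\varepsilon_r(q)$ be the proportion of singular quadratic forms in $r$ variables over $\F_q$. Finally, put
\[
 \theta=\frac1{300\,n(n+2)(n+6)}.
\]

\begin{corollary}[Nodal reduction everywhere]\label{cor:nodal}
Let $R_0=\Z$.
\begin{enumerate}
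\item[(i)] The probability that all singular points of all fibers of $H_f\cap\cX$ are ordinary double points is
$v\prod_{x\in\cX^\circ}\bigl(1-\varepsilon_r(q_x)q_x^{-r-1}\bigr)+O(d^{-1/40})$,
where $v$ is the corresponding probability at the vertices.
\item[(ii)] Let $n=2$. For uniform coefficients in $\{-1,1\}$, the probability that $H_f$ is a stable curve over $\Z[1/2]$ tends to
\[
 \frac{75}{56}\cdot\frac{\zeta(4)^2}{\zeta(2)\zeta(3)}=0.793\ldots.
\]
For uniform coefficients in $\{0,1\}$, the probability that $H_f$ is a stable curve over $\Z$ tends to $(59/64)^3\zeta(4)^2/(\zeta(2)\zeta(3))=0.464\ldots$.
\item[(iii)] The probability that there is a prime $p$ for which $H_f\cap\cX_p$ has a positive-dimensional singular locus is $O(\exp(-d^{\theta/2}))$.
\end{enumerate}
\end{corollary}

Regularity of the total space is a condition modulo $p^2$, so it is not a Taylor condition. For it we obtain the analog, with bounded coefficients, of Wang's theorem on small sections of hermitian line bundles \cite[Theorem~1.1]{Wang}.

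\begin{theorem}[Regularity in a subexponential range]\label{thm:regular}
Let $R_0=\Z$. The probability that $f\notin\fm_{\cX,x}^2$ for every closed point $x$ of characteristic at most $\exp(d^{\theta/2})$ is
\[
 v'\,\zeta_{\cX^\circ}(r+2)^{-1}+O(d^{-1/40}),
\]
where $v'$ is the probability that $f\notin\fm_{\cX,x}^2$ at every closed vertex of $\cX$.
\end{theorem}

\begin{remark}
We do not remove the bound on the characteristic in Theorem~\ref{thm:regular}. Doing so is a squarefree-value problem for the discriminant, for which Poonen assumes the $abc$ conjecture even when the coefficients are large \cite[Theorem~5.1]{Poonen04}. Theorem~\ref{thm:main} and Corollary~\ref{cor:nodal} have no such restriction.
\end{remark}

\subsection*{The auxiliary-slicing argument}

Suppose that bad points with large residue field occur on an integral subscheme $Y$ with probability $\pi$. Split the coefficients to write $f=g+h$, and take $M$ independent copies $h^{(1)},\ldots,h^{(M)}$ of $h$. The translates of $Z$ by their jets have codimension $\delta+1$. Hence one polynomial of degree $L\asymp M^{1/(\delta+1)}$ in the jet variables vanishes on all of them. Substituting the jet of $g$ gives a hypersurface that contains the bad points on $Y$ of every $g+h^{(j)}$. Only
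\[
 \exp\bigl(d^{O(1)}L^{\delta+1/2}\bigr)
\]
hypersurfaces can arise, whereas there are $M\asymp L^{\delta+1}$ independent trials. When $L$ is a large power of $d/\pi$, this forces one hypersurface, chosen without knowledge of $h$, to carry a fixed proportion of the probability. We cut $Y$ by it, freeze $g$, and repeat with the remaining coefficients. The process ends at a single closed point, where the probability is very small.

This argument applies at points having a coordinate that avoids certain short relations with coefficients $0,\pm1$. At every other point, either the jet is equidistributed or all nonzero coordinates are roots of unity of small order. In the latter case we use a version, with bounded coefficients, of the triangular $Q$-adic Taylor tower of Zhang and Yang \cite{ZY}. Further attributions are collected in Section~\ref{sec:previous}.

\subsection*{Organization}

Section~\ref{sec:local} constructs the auxiliary polynomial and proves the anticoncentration estimate. Section~\ref{sec:recursion} runs the recursion, treats the remaining points, and proves Theorem~\ref{thm:main}. Section~\ref{sec:consequences} proves Theorem~\ref{thm:regular} and Corollary~\ref{cor:nodal} and compares the method with earlier ones.

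\section{Local equations, auxiliary polynomials, and anticoncentration}\label{sec:local}

Fix a Taylor condition $Z$ of codimension $c\ge2$. Constants $C$ and implied constants depend only on $\nu$, $\cX\subseteq\Pj^n$, and $Z$, and $d$ is large in terms of these data. Let $\sigma$ be the least positive mass of $\nu$. We use the parameters
\begin{equation}\label{eq:parameters}
 T=\lfloor d^\theta\rfloor,\qquad K=T^3,\qquad E=K^{n+6},\qquad \ell_0=(2E^2)^n.
\end{equation}
The choice of $\theta$ gives $\ell_0^{n+2}\le d^{1/40}$, and in particular $E\le d^{1/240}$.

\subsection{Triangular equations on a chart}

Work on a standard chart $\A^n_\Z$ with coordinates $z=(z_1,\ldots,z_n)$. Let $U$ be the part of $\cX$ in this chart and let $F$ be the dehomogenization of $f$. Put $s=(m+1)^n$. Index the coordinates $y_\beta$ of $\A^s$ by $\beta\in\{0,\ldots,m\}^n$, in lexicographic order. For a polynomial $G$ put
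\[
 \tau_aG=\bigl(\partial^{[\beta]}G(a)\bigr)_\beta,
\]
where $\partial^{[\beta]}$ is the Hasse derivative. Thus $\tau_aG$ is the class of $G(a+u)$ modulo $(u_1^{m+1},\ldots,u_n^{m+1})$. Restriction of jets is a surjection of vector bundles $U\times\A^s\to J^m|_U$. Let $W$ be the inverse image of $Z$. Its fibers over $U$ have dimension at most $s-c$. A closed point $x\in U$ is bad for $G\in\Z[z]$ when $(x,\tau_xG)\in W$. We may assume that $W$ is nonempty.

The units of a jet algebra form a dense orbit under multiplication, so no fiber of $Z$ contains a unit. Therefore
\begin{equation}\label{eq:bad-zero}
 G(x)=0\quad\text{whenever $x$ is bad for $G$.}
\end{equation}

A \emph{triangular system} is a family $(G_\beta)_{\beta\in I}$ in $\Z[z,y]$, with $\#I=c$, such that $G_\beta$ has positive degree in $y_\beta$ and otherwise involves only $z$ and the $y_{\beta'}$ with $\beta'<\beta$ and $\beta'\notin I$. A field-valued point \emph{satisfies} the system if every $G_\beta$ vanishes there and the leading coefficient of every $G_\beta$ with respect to $y_\beta$ does not.

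\begin{lemma}[Triangular covering]\label{lem:triangular}
There is a finite set $\mathcal T$ of triangular systems such that every field-valued point of $W$ satisfies one of them. In particular, $\mu_x\le Cq_x^{-c}$.
\end{lemma}

\begin{proof}
By Noetherian induction, it suffices to find one system satisfied on a dense open subset of a given irreducible closed subset of $W$. Let $(a,y)$ be its generic point. Call $\beta$ dependent if $y_\beta$ is algebraic over the field generated by $\kappa(a)$ and the earlier coordinates. The remaining coordinates are algebraically independent over $\kappa(a)$, so at least $c$ indices are dependent. Let $I$ consist of $c$ of them. For $\beta\in I$, take the minimal polynomial of $y_\beta$ over the field generated by $\kappa(a)$ and the earlier coordinates that are not dependent. Clearing denominators and lifting to $\Z$ gives $G_\beta$.

Above a closed point $x$, a system is satisfied by at most $Cq_x^{s-c}$ vectors in $\kappa(x)^s$. This gives the last assertion.
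\end{proof}

An integer polynomial has \emph{size at most $L$} if its total degree is at most $L$ and the sum of the absolute values of its coefficients is at most $e^L$. Such bounds add under multiplication. Let $\cB(L)\subseteq\Z[z]$ be the set of polynomials of size at most $L$. Every sum of terms of $F$ lies in $\cB(d)$. If $g\in\cB(d)$, then the entries of $\tau_zg$ lie in $\cB(2d)$.

\begin{lemma}[Pseudodivision]\label{lem:division}
Let $v$ be a tuple of variables. Fix finitely many $G_i\in\Z[v,t_i]$, of degree $e_i\ge1$ in $t_i$ and with leading coefficient $b_i\in\Z[v]$, and put $b=\prod_ib_i$. For each integer $L\ge1$ there is a $\Z[v]$-linear map $\red_L$, defined on polynomials of degree at most $L$ in each $t_i$, such that
\[
 \red_L(G)\equiv b^LG\pmod{(G_i)_i},\qquad \deg_{t_i}\red_L(G)<e_i.
\]
It sends each monomial in the $t_i$ to a polynomial of size $O(L)$, with a constant depending only on the $G_i$.
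\end{lemma}

\begin{proof}
Put $R_{i,0}=1$ and $R_{i,k+1}=b_it_iR_{i,k}-c_{i,k}G_i$, where $c_{i,k}$ is the coefficient of $t_i^{e_i-1}$ in $R_{i,k}$. Then $R_{i,k}\equiv(b_it_i)^k$, its degree in $t_i$ is less than $e_i$, and its size is $O(k)$. Send $\prod_it_i^{k_i}$ to $\prod_ib_i^{L-k_i}R_{i,k_i}$.
\end{proof}

\subsection{Counting and intersecting arithmetic hypersurfaces}

For a nonempty closed subscheme $Y\subseteq\A^n_\Z$ and $L\ge1$, let $\phi_Y(L)$ be the logarithm of the cardinality of the image of $\cB(L)$ in $\cO(Y)$. It can only decrease on passing to a closed subscheme, and
\begin{equation}\label{eq:phi-trivial}
 \log2\le\phi_Y(L)\le C_nL^{n+1}.
\end{equation}

\begin{lemma}[Number of hypersurfaces]\label{lem:count}
Let $Y_0$ be a reduced irreducible component of the closure of $U$ in $\A^n_\Z$. Then $\phi_{Y_0}(L)\le CL^\delta$. If $Y\subseteq Y_0\cap V(p)$, then $\phi_Y(L)\le CL^r\log p$.
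\end{lemma}

\begin{proof}
The polynomials of degree at most $L$ span a free $R_0$-submodule of $\cO(Y_0)$. Its rank is the Hilbert function of an $r$-dimensional affine variety, hence is $O(L^r)$. This proves the second assertion, and the first when $R_0$ is a field.

Let $R_0=\Z$. Choose a tuple $v$ of $r$ coordinates forming a transcendence basis of the function field of $Y_0$. Each other coordinate satisfies an equation over $\Z[v]$ whose leading coefficient is nonzero on $Y_0$. Apply Lemma~\ref{lem:division} to these equations. Since $\cO(Y_0)$ is a domain, the image of $G\in\cB(L)$ is determined by $\red_{\lceil L\rceil}(G)$. That polynomial has size $O(L)$ and is supported on a fixed set of $O(L^r)$ monomials.
\end{proof}

\begin{lemma}[Arithmetic B\'ezout inequality]\label{lem:bezout}
There is a function $w\ge1$ on integral closed subschemes of $\A^n_\Z$ with the following property. If $L\ge1$ and $G\in\cB(L)$ is nonzero on $Y$, then the reduced irreducible components $Y'$ of $Y\cap V(G)$ satisfy
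\[
 \sum_{Y'}w(Y')\le3L\,w(Y).
\]
\end{lemma}

\begin{proof}
Let $\overline Y\subseteq\Pj^n_\Z$ be the closure, let $\deg_\Q$ denote the degree of the generic fiber, and let $\operatorname{ht}$ be the height of cycles attached to $\cO(1)$ with the Fubini--Study metric. We use three facts from \cite[\S\S3.1--3.2]{BGS}. The height is additive and is nonnegative on effective cycles. For a cycle in characteristic $p$, it is the degree multiplied by $\log p$. For an integral form $\widetilde G$ of degree $e$ that is nonzero on $\overline Y$,
\[
 \operatorname{ht}(\operatorname{div}\widetilde G|_{\overline Y})
 \le e\operatorname{ht}(\overline Y)+\deg_\Q(\overline Y)\log\|\widetilde G\|_{\sup}.
\]
Put $w(Y)=\deg_\Q(\overline Y)+2\operatorname{ht}(\overline Y)$, which is at least $1$. Homogenize $G$ to degree $\lfloor L\rfloor$. Its supremum norm is at most $e^L$, and its divisor on $\overline Y$ has generic degree at most $L\deg_\Q(\overline Y)$. The closure of each $Y'$ occurs in this divisor, and the inequality follows.
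\end{proof}

\subsection{The auxiliary polynomial}

Put $\epsilon=1/(2c-2)$, so that $\epsilon\le1/2$. The constant in the next lemma does not depend on $Y$.

\begin{lemma}[Siegel's lemma on a subscheme]\label{lem:siegel}
There is $C_0$ with the following property. Let $Y\subseteq\A^n_\Z$ be a nonempty closed subscheme, let $L\ge C_0$, and let $u,v$ be positive integers with $C_0v\le u\le e^L$. Every system of $v$ homogeneous linear equations in $u$ unknowns with coefficients in $\cB(L)$ has a nonzero solution in $\cO(Y)^u$ whose entries are represented in $\cB(L^{1+\epsilon})$.
\end{lemma}

\begin{proof}
Put $\Gamma=3^{2(n+2)/\epsilon}$, $k=\lfloor\epsilon\log_3L\rfloor$, and $L_j=3^jL$. Then $L_k\le L^{1+\epsilon}$ and $\Gamma^k\ge L^{2n+4}/\Gamma$. Take $C_0\ge\Gamma$ sufficiently large. By \eqref{eq:phi-trivial}, there is $j<k$ with $\phi_Y(3L_j)<\Gamma\phi_Y(L_j)$.

The system maps $\cB(L_j)^u$ into $\cB(3L_j)^v$. Since $u\phi_Y(L_j)>v\phi_Y(3L_j)$, two vectors that are distinct in $\cO(Y)^u$ have the same image in $\cO(Y)^v$. Their difference is a solution, and its entries have size at most $L_j+1\le L_k$.
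\end{proof}

\begin{proposition}[One slice through many bad points]\label{prop:auxiliary}
There is $C_1$ with the following property. Let $Y\subseteq\A^n_\Z$ be integral and closed. Let $L,M$ be positive integers with $M\le L^c/C_1$, and let $h^{(1)},\ldots,h^{(M)}\in\cB(d)$. Then there is $P\in\Z[z,y]$, of degree at most $sL$ in $y$ and nonzero in $\cO(Y)[y]$, such that for every $g\in\cB(d)$ the polynomial $P(z,\tau_zg)$
\begin{enumerate}
\item[(i)] has size at most $C_1(dL)^{1+\epsilon}$, and
\item[(ii)] vanishes at every point of $Y\cap U$ that is bad for some $g+h^{(j)}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Seek $P$ of degree at most $L$ in each $y_\beta$, with $(L+1)^s$ unknown coefficients in $\Z[z]$. For each system in $\mathcal T$, apply Lemma~\ref{lem:division} with $v=(z,(y_\beta)_{\beta\notin I})$, and impose
\begin{equation}\label{eq:interpolation}
 \red_L\bigl(P(z,y-\tau_zh^{(j)})\bigr)=0\quad\text{in }\cO(Y)[y]\qquad(1\le j\le M).
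\end{equation}
The left side has degree $O(L)$ in $y$ and bounded degree in $c$ of these variables. It therefore involves $O(L^{s-c})$ monomials in $y$. Thus \eqref{eq:interpolation} amounts to $O(ML^{s-c})$ linear equations with coefficients of size $O(dL)$. For large $C_1$, Lemma~\ref{lem:siegel} gives a nonzero solution with entries of size $O((dL)^{1+\epsilon})$. Substituting $\tau_zg$ adds $O(dL)$ to the size, which proves (i).

If $x\in Y\cap U$ is bad for $g+h^{(j)}$, then $(x,\tau_xg+\tau_xh^{(j)})$ satisfies a system in $\mathcal T$. Evaluating \eqref{eq:interpolation} there gives $b^LP(x,\tau_xg)=0$ with $b\ne0$. This proves (ii).
\end{proof}

\subsection{Jets at free points}

We must show that the slice in Proposition~\ref{prop:auxiliary} rarely contains $Y$. A finite family in an abelian group is \emph{dissociated} if it satisfies no nontrivial relation with coefficients $0,\pm1$. An element $a$ of a field is \emph{free} if
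\[
 1,\ a^\ell,\ a^{2\ell},\ \ldots,\ a^{(K-1)\ell}
\]
is dissociated for $\ell=1$ or for $\ell=K^3$. Such an element is nonzero and generates a field with at least $2^K$ elements. A point of $\A^n_\Z$ is free if one of its coordinates is free. Relations persist under specialization, so an integral subscheme containing a free point has a free generic point.

In this subsection, $k$ is an algebraically closed field in which $\gamma\ne0$, and $a\in k^n$ is free. An \emph{additive polynomial} in $k[y]$ is a linear form in characteristic zero, and a linear combination of the $y_\beta^{p^i}$ in characteristic $p$. These are exactly the polynomials with $P(y+y')=P(y)+P(y')$. For $0\le b<(n+2)s$, let $F_b$ be the sum of the terms of $F$ whose degrees lie in $[bK^5,(b+1)K^5)$. These intervals are contained in $[0,d]$, and the $F_b$ are independent.

\begin{lemma}[Additive polynomials]\label{lem:additive}
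If $P\ne0$ is additive of degree at most $2^T$ and $t\in k$, then
\[
 \Prob\bigl(P(\tau_aF_b)=t\bigr)\le e^{-\sigma T}.
\]
\end{lemma}

\begin{proof}
Say that $a_1$ is free, with exponent $\ell$. Write $P=\sum_{i=0}^{i_0}\sum_\beta c_{i\beta}y_\beta^{p^i}$ with $p^{i_0}\le2^T$. In characteristic zero, take $i_0=0$ and read $p^0=1$. Let $a^{(i)}$ be the coordinatewise $p^i$th power of $a$. For $G\in\Z[z]$ one has $P(\tau_aG)=\lambda(G)$, where
\[
 \lambda(G)=\sum_{i,\beta}c_{i\beta}\,\partial^{[\beta]}G(a^{(i)})
\]
is a $k$-linear functional on $k[z]$. The elements $a_1^{(i)}$ are distinct, since otherwise $a_1$ would lie in a field with at most $2^T$ elements. By the Chinese remainder theorem, $\lambda$ induces a nonzero functional on the quotient
\[
 \mathcal A=\prod_{i=0}^{i_0}k[z]\big/\bigl((z_l-a_l^{(i)})^{m+1}:1\le l\le n\bigr)
\]
of $k[z]$, which has dimension $\Delta\le s(T+1)$. The span in $\mathcal A$ of the monomials of degree at most $j$ grows strictly with $j$ until it equals $\mathcal A$. Hence $\mathcal A$ has a basis $\mathcal M$ of monomials of degree less than $\Delta$.

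Consider the vectors
\[
 v_j=\bigl(\lambda(z_1^{bK^5+j\ell}\mu)\bigr)_{\mu\in\mathcal M}\in k^\Delta\qquad(0\le j<K).
\]
All the monomials displayed here belong to the block $F_b$. The $v_j$ are dissociated. Indeed, a relation would give a nonzero polynomial $G$ of degree less than $K$, with coefficients $0,\pm1$, such that $\lambda$ vanishes on $z_1^{bK^5}G(z_1^\ell)\mathcal A$. But $a_1\ne0$ and $G(a_1^{\ell p^i})=G(a_1^\ell)^{p^i}\ne0$, so this ideal is $\mathcal A$.

Choose a maximal set of monomials in the block whose values under $\lambda$ are dissociated, and let $u$ be its cardinality. The value of any monomial in the block is a combination of these $u$ values with coefficients $0,\pm1$. The $v_j$ have $2^K$ distinct subset sums, so $2^K\le(2K+1)^{u\Delta}$. Since $K=T^3$, it follows that $u\ge T$.

Choose $t_0,t_1$ in the support of $\nu$ that are distinct in $k$. Sample each of the $u$ selected coefficients as follows. With probability $2\sigma$ it is active, and is then uniform on $\{t_0,t_1\}$; otherwise it follows the remaining part of $\nu$. Given the active set and all other coefficients, at most one assignment of the active coefficients gives the value $t$. Averaging over the active set bounds the probability by $(1-\sigma)^u\le e^{-\sigma T}$.
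\end{proof}

\begin{lemma}[Equations of subgroups]\label{lem:subgroup}
A nonzero polynomial of least degree vanishing on a subgroup $G\subseteq k^s$ is additive.
\end{lemma}

\begin{proof}
Let $P$ be such a polynomial. For $g\in G$, the polynomial $P(y+g)-P(y)$ has smaller degree and vanishes on $G$, so it is zero. Hence all Hasse derivatives of $P$ are invariant under $G$. For $\alpha\ne0$, the polynomial $\partial^{[\alpha]}P-\partial^{[\alpha]}P(0)$ therefore vanishes on $G$, and it too is zero by minimality. Taylor's formula and $P(0)=0$ give $P(y+y')-P(y)=P(y')$.
\end{proof}

\begin{proposition}[Anticoncentration on hypersurfaces]\label{prop:diffuse}
Put $\eta=\exp(-\sigma2^{-s}T/(s+1))$. The terms of $F$ can be partitioned, independently of $k$ and $a$, as $F=h_0+\cdots+h_{n+1}$ so that
\[
 \Prob\bigl(P(\tau_ah_t)=0\bigr)\le\eta\qquad(0\le t\le n+1)
\]
for every nonzero $P\in k[y]$ of degree at most $1/\eta$.
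\end{proposition}

\begin{proof}
Give $s$ of the blocks $F_b$ to each $h_t$, and give all other terms to $h_{n+1}$. Conditioning on those other terms only translates $P$. Let $X_0,\ldots,X_{s-1}\in k^s$ be the jets at $a$ of the blocks in $h_t$, and put $\rho=e^{-\sigma T}$. We claim that
\begin{equation}\label{eq:variety}
 \Prob(X_0+\cdots+X_j\in V)\le2D^j\rho^{2^{-j}}
\end{equation}
whenever $0\le j<s$, $D^{2^j}\le2^T$, and $V\subseteq\A^s_k$ is an irreducible variety of dimension at most $j$ and degree at most $D$.

For $j=0$, apply Lemma~\ref{lem:additive} to a coordinate function. Let $j\ge1$, put $S=X_0+\cdots+X_{j-1}$, and let $X_j'$ be an independent copy of $X_j$. By Cauchy--Schwarz,
\[
 \Prob(S+X_j\in V)^2\le\Prob\bigl(S\in(V-X_j)\cap(V-X_j')\bigr).
\]
The group $G$ of translations preserving $V$ lies in a translate of $V$, hence in a hypersurface of degree at most $D$. Lemmas~\ref{lem:subgroup} and~\ref{lem:additive} give $\Prob(X_j-X_j'\in G)\le\rho$. Outside this event, B\'ezout's inequality shows that the intersection has at most $D^2$ components, each of dimension less than $j$ and degree at most $D^2$. By induction, the right side is at most
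\[
 \rho+2D^{2j}\rho^{2^{1-j}}\le4D^{2j}\rho^{2^{1-j}}.
\]
This proves \eqref{eq:variety}. Take $D=1/\eta$ and $j=s-1$, which is permitted by the choice of $\eta$. Summing over the components of $V(P)$ gives the bound $2D^s\rho^{2^{1-s}}=2\eta^{s+2}\le\eta$.
\end{proof}

\section{The slicing recursion and the sieve over all closed points}\label{sec:recursion}

\subsection{Elimination of free bad points}

Let $0\le t\le n+1$. A \emph{stage of level $t$ and complexity $D$} consists of fixed values of $h_{t+1},\ldots,h_{n+1}$ and an integral closed subscheme $Y\subseteq\A^n_\Z$, subject to the following conditions:
\begin{equation}\label{eq:stage}
 \dim Y\le t,\qquad w(Y)\le D,\qquad \phi_Y(L)\le dL^{c-1}\quad(L\ge1),
\end{equation}
and, given these values, $F$ has a free bad point on $Y$ with probability at least $1/D$. Put $B=3c+11$.

\begin{proposition}[Descent by one slice]\label{prop:step}
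Suppose that $t\ge1$, $D\ge d$, and $D^B\le1/\eta$. If there is a stage of level $t$ and complexity $D$, then there is a stage of level $t-1$ and complexity $D^B$.
\end{proposition}

\begin{proof}
Condition on the values in the given stage. Write $F=g+h$, where $h=h_0+\cdots+h_{t-1}$ and $g$ is a fixed translate of $h_t$. Let $\pi\ge1/D$ be the probability of a free bad point on $Y$. Since $\pi>0$, the generic point $a$ of $Y$ is free and $\gamma\ne0$ in $\kappa(a)$. Put
\[
 L=\lceil D^{2c+4}\rceil,\qquad M=\lfloor L^c/C_1\rfloor,\qquad L^*=C_1(dL)^{1+\epsilon}\le D^{3c+8}.
\]
Call $G\in\cB(L^*)$ a \emph{slice} if it is nonzero on $Y$. We claim that there are a value $g_0$ of $g$ and a slice $G$ with
\begin{equation}\label{eq:concentration}
 \Prob_h\bigl(g_0+h\text{ has a free bad point on }Y\cap V(G)\bigr)>\pi/15.
\end{equation}

Suppose not. Take independent copies $h^{(1)},\ldots,h^{(M)}$ of $h$, independent also of $g$. Let $\mathcal E$ be the event that $g+h^{(j)}$ has a free bad point on $Y$ for at least $u=\lceil\pi M/2\rceil$ indices $j$. The expected number of such indices is $\pi M$, so
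\begin{equation}\label{eq:lower}
 \Prob(\mathcal E)\ge\pi/2\ge1/(2D).
\end{equation}

Choose $P$ by Proposition~\ref{prop:auxiliary}, as a function of the $h^{(j)}$ alone. The polynomial $P(a,y)$ is nonzero and has degree at most $sL\le1/\eta$. By Proposition~\ref{prop:diffuse}, $P(z,\tau_zg)$ is a slice except with probability at most $\eta$. If it is a slice and $\mathcal E$ occurs, then the following event $\mathcal E'$ occurs: there is a slice $G$ such that $g+h^{(j)}$ has a free bad point on $Y\cap V(G)$ for at least $u$ indices $j$.

Now fix $g$. For a fixed slice $G$, the events indexed by $j$ are independent, and each has probability at most $\pi/15$. At least $u$ of them occur with probability at most
\[
 \binom Mu\Bigl(\frac\pi{15}\Bigr)^u\le\Bigl(\frac{2e}{15}\Bigr)^u\le e^{-u}.
\]
These events depend only on the image of $G$ in $\cO(Y)$. Hence $\Prob(\mathcal E')\le\exp(\phi_Y(L^*)-u)$. Since $(1+\epsilon)(c-1)=c-1/2$, we have
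\[
 \phi_Y(L^*)\le CD^{c+1/2}L^{c-1/2},\qquad
 u\ge\frac{L^c}{CD}\ge C^{-1}D^{c+1}L^{c-1/2}.
\]
As $D\ge d$ is large, it follows that $\Prob(\mathcal E)\le\eta+e^{-D}<1/(2D)$. This contradicts \eqref{eq:lower} and proves \eqref{eq:concentration}.

By Lemma~\ref{lem:bezout}, the components $Y'$ of $Y\cap V(G)$ satisfy $\sum w(Y')\le3D^{3c+9}$, which also bounds their number. One of them therefore contains a free bad point of $g_0+h$ with probability at least $D^{-3c-10}/45\ge D^{-B}$. It has dimension less than $\dim Y$, satisfies $w(Y')\le D^B$, and inherits the bound on $\phi_Y$. Together with the value of $h_t$ determined by $g_0$, it is the required stage.
\end{proof}

\begin{theorem}[Estimate for free points]\label{thm:free}
There is $\epsilon_1>0$ with the following property. Let $Y\subseteq\A^n_\Z$ be integral and closed, with $w(Y)\le d$ and $\phi_Y(L)\le dL^{c-1}$ for all $L\ge1$. Then $F$ has a free bad point on $Y$ with probability at most $e^{-\epsilon_1T}$.
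\end{theorem}

\begin{proof}
Define $\epsilon_1$ and $D$ by $D=e^{\epsilon_1T}=\eta^{-1/(2B^{n+1})}$. Then $D\ge d$. If the probability were at least $1/D$, then $Y$ would be a stage of level $n+1$ and complexity $D$. Applying Proposition~\ref{prop:step} $n+1$ times gives a stage of level $0$ and complexity $\eta^{-1/2}$. Its subscheme is one free closed point $x\in U$, which is bad with conditional probability at least $\eta^{1/2}$. But badness forces $F(x)=0$ by \eqref{eq:bad-zero}. Proposition~\ref{prop:diffuse}, applied to $h_0$, bounds the probability of this by $\eta$, a contradiction.
\end{proof}

\subsection{Equidistribution at tame points}

Blanksby and Montgomery \cite{BM} proved that a nonzero algebraic integer of degree $e$ is a root of unity if all its conjugates have modulus at most $1+(30e^2\log6e)^{-1}$. Together with $\varphi(j)\ge\sqrt{j/2}$, this gives the following statement for all large $H$.

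\begin{quote}
(K) If a monic $g\in\Z[t]$ has degree at most $H$ and all its roots have modulus at most $\exp(H^{-3})$, then $g$ is a product of factors $t$ and cyclotomic polynomials $\Phi_j$ with $j\le2H^2$.
\end{quote}

For a closed point $x\in\cX$ of characteristic $p$, put
\[
 A_x=\cO_{\cX,x}/(\fm_x^{m+1},p^2).
\]
Since $\kappa(x)/\F_p$ is separable, $A_x/pA_x$ is the jet algebra at $x$. In particular, $\#A_x\le q_x^{2N_m}$. After a trivialization of $\cO(d)$, the form $f$ has an image in $A_x$. For a finite set $S$ of closed points, put $A_S=\prod_{x\in S}A_x$ and $q_S=\prod_{x\in S}q_x$.

Call $S\subseteq\cX^\circ$ \emph{tame} if $\log q_S\le K^{n+5}$ and one of the following holds:
\begin{enumerate}
\item[(a)] the product of the distinct characteristics occurring in $S$ is at most $d^{1/10}$;
\item[(b)] $S=\{x\}$, and in some standard chart $x$ has a coordinate that is neither zero nor a root of unity of order at most $2E^2$.
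\end{enumerate}
A point $x$ is tame if $\{x\}$ is tame. Case (b) of the next lemma follows Konyagin's argument \cite{Konyagin}; see also \cite{BV}.

\begin{lemma}[Equidistribution]\label{lem:equidistribution}
Let $S$ be tame and let $\Omega\subseteq A_S$. Given the vertex coefficients, the image of $f$ lies in $\Omega$ with probability $\#\Omega/\#A_S+O(\exp(-d^{1/3}))$.
\end{lemma}

\begin{proof}
Let $N$ be the square of the product of the distinct characteristics in $S$. Then $N$ kills $A_S$ and is prime to $\gamma$, and both $N$ and $\#A_S$ are less than $2^E$. By Fourier inversion, it suffices to bound by $\exp(-d^{1/2})$ the conditional Fourier coefficient of each nonzero character $\psi:A_S\to N^{-1}\Z/\Z$.

Write $\|t\|$ for the distance from $t$ to $\Z$. We have
\[
 1-|\widehat\nu(t)|^2=\sum_{i,j}\nu(i)\nu(j)\bigl(1-\cos2\pi(i-j)t\bigr)\ge\|\gamma t\|^2/C,
\]
because $\gamma$ is an integer combination of the differences $i-j$. It is therefore enough to prove
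\begin{equation}\label{eq:fourier}
 \sum_\omega\|\gamma\psi(x^\omega)\|^2\ge d^{0.55},
\end{equation}
where the indices of the vertex coefficients are omitted.

Choose $x\in S$ such that $\psi$ is nonzero on $A_x$. Renumber the coordinates so that $x_0x_1\ne0$ at $x$ and, in case (b), so that $z_1=x_1/x_0$ is the specified coordinate. Let $A$ be the product of the factors of $A_S$ at which $x_0x_1\ne0$, and use $x_0^d$ as the trivialization there. A monomial divisible by $(x_0x_1)^{m+1}$ vanishes in the other factors, and its coefficient is not a vertex coefficient.

The ring $A$ is a quotient of $\Z[z]$ and has length less than $E$ as an abelian group. As in Lemma~\ref{lem:additive}, it is spanned by monomials of degree less than $E$. Choose such a monomial $\mu$ with $\psi(\mu)\ne0$. Likewise, $1,z_1,\ldots,z_1^{E-1}$ span the subring $A_1$ generated by $z_1$. An element of $A_1$ that is a unit in $A$ is a unit in $A_1$, by finiteness. Consequently,
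\begin{equation}\label{eq:nonvanishing}
 \text{for each unit $\varepsilon\in A_1$ there is $0\le i<E$ with }\psi(\mu\varepsilon z_1^i)\ne0.
\end{equation}
Let $u_j\in(-N/2,N/2]$ be the integer with $u_j/N\equiv\gamma\psi(\mu z_1^j)$. The indices $m<j<d-E-m$ contribute $(u_j/N)^2$ to \eqref{eq:fourier}. By \eqref{eq:nonvanishing}, no $E$ consecutive $u_j$ vanish. In case (a) we have $N\le d^{1/5}$, so the sum is at least $d^{3/5}/(2E)$, as required.

In case (b), we show that any $2E^5$ consecutive indices include one with $|u_j|\ge N/E$. This gives the sufficient lower bound $d/(4E^7)$. Suppose that $|u_j|<N/E$ for $j_0\le j<j_0+2E^5$. Since $\#A<2^E$, two subset sums of $1,z_1,\ldots,z_1^{E-1}$ coincide. Multiplying their difference by a signed power of the variable, we obtain a monic $G$ of degree $E$ with $G(z_1)=0$ and with at most $E$ nonzero coefficients, all equal to $\pm1$. The $u_j$ satisfy the recurrence of $G$ modulo $N$. In the chosen range they satisfy it in $\Z$, since the relevant sums have modulus less than $N$. Thus the vectors
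\[
 v_j=(u_{j_0+j},\ldots,u_{j_0+j+E-1})\qquad(0\le j\le E^5)
\]
satisfy $v_j=\mathsf C^jv_0$, where $\mathsf C$ is the companion matrix of $G$, and $v_0\ne0$.

Let $g\in\Q[t]$ be monic of least degree $k$ with $g(\mathsf C)v_0=0$. It divides $G$, so it has integer coefficients and its roots have modulus less than $2$. The coordinates of $v_{E^5}$ in terms of the independent integer vectors $v_0,\ldots,v_{k-1}$ are the coefficients of $t^{E^5}\bmod g$. By Cramer's rule they have modulus at most $k!(N/E)^k\le N^E$. Hence each root $\alpha$ of $g$ satisfies
\[
 |\alpha|^{E^5}\le2^EN^E\le\exp(E^2).
\]
By (K) and hypothesis (b), $g(z_1)$ is nonzero at $x$, so it is a unit in $A_1$. The relation $g(\mathsf C)v_0=0$ now contradicts \eqref{eq:nonvanishing} with $\varepsilon=z_1^{j_0}g(z_1)$.
\end{proof}

\begin{proposition}[Sieve over tame points]\label{prop:tame}
For each closed $x\in\cX^\circ$, let $\Omega_x\subseteq A_x$ be stable under units and have density $\mu_x\le Cq_x^{-\delta-1}$. Given the vertex coefficients, the probability that $f$ avoids $\Omega_x$ at every tame point is
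\[
 \prod_{x\in\cX^\circ}(1-\mu_x)+O(d^{-1/40}).
\]
\end{proposition}

\begin{proof}
Put $R=d^{1/20}$ and $\mu_S=\prod_{x\in S}\mu_x$. The series $\sum_xq_x^{-u}$ converges for $u>\delta$. Hence there are $O(Q^{\delta+1})$ finite sets $S$ with $q_S\le Q$, and
\begin{equation}\label{eq:rankin}
 \sum_{q_S>R}\mu_S\le R^{-1/2}\prod_x\bigl(1+Cq_x^{-\delta-1/2}\bigr)=O(R^{-1/2}).
\end{equation}
In particular, there are at most $e^E$ tame points. By Lemma~\ref{lem:equidistribution} and \eqref{eq:rankin}, those with $q_x>R$ contribute $O(R^{-1/2})$.

Every $S$ with $q_S\le R^2$ is tame. Let $\Sigma$ be the random set of points of $\cX^\circ$ with $q_x\le R$ at which $f$ lies in $\Omega_x$. Then
\[
 \Bigl|\mathbf 1_{\Sigma=\varnothing}-\sum_{S\subseteq\Sigma,\ q_S\le R}(-1)^{\#S}\Bigr|
 \le\#\{S\subseteq\Sigma:R<q_S\le R^2\}.
\]
Indeed, if $x\in\Sigma$, pair each $S\not\ni x$ with $S\cup\{x\}$. A pair fails to cancel only if $q_S\le R<q_Sq_x\le R^2$. Taking expectations and using Lemma~\ref{lem:equidistribution} and \eqref{eq:rankin} gives
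$\Prob(\Sigma=\varnothing)=\sum_S(-1)^{\#S}\mu_S+O(R^{-1/2})$,
where the sum runs over all finite sets of closed points of $\cX^\circ$. This sum is the stated product.
\end{proof}

\subsection{The Taylor tower at cyclotomic points}

A closed point of a standard chart is \emph{cyclotomic} if its characteristic exceeds $d^{1/10}$, it is not the origin, and each of its coordinates is zero or a root of unity of order at most $2E^2$.

\begin{lemma}[Trichotomy]\label{lem:trichotomy}
A closed point of $U$ that is not free has degree at most $K^n$ over its prime field. Every closed point of $U\cap\cX^\circ$ is free, tame, or cyclotomic.
\end{lemma}

\begin{proof}
Let $x$ be a point of characteristic $p$ that is not free. For each coordinate $a$ there are nonzero polynomials $G_1,G_2$ of degree less than $K$, with coefficients $0,\pm1$, such that $G_1(a)=G_2(a^{K^3})=0$. This proves the first assertion.

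Choose a monic irreducible factor $g\in\Z[t]$ of $G_1$ with $g(a)=0$. The complex roots of $G_1$ and $G_2$ have modulus less than $2$. If $g$ does not divide $G_2(t^{K^3})$, then $p$ divides their nonzero resultant, so $p\le(K2^{K^4})^K\le\exp(K^5)$. If it does divide, then its roots have modulus less than $2^{1/K^3}$. By (K), $a$ is then zero or a root of unity of order at most $2K^2$.

Now let $x\in\cX^\circ$. If $\log p>K^5$, the second alternative holds for every coordinate, and $x$ is cyclotomic. Otherwise $\log q_x\le K^{n+5}$, and $x$ is tame unless it is cyclotomic.
\end{proof}

In \cite{ZY}, a uniform polynomial over a finite field is expanded in powers of a polynomial $Q$, and its normal derivatives along $Q=0$ form a triangular system in independent blocks. Powers of $Q$ are not compatible with a prescribed set of coefficients. For $Q=1-z^\ell$ we replace $Q^k$ by the Prouhet product $\prod_{j<k}(1-z^{2^j\ell})$. Away from characteristics dividing $2\ell$, it has the same order of vanishing along $Q=0$, and its coefficients are $0,\pm1$.

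\begin{proposition}[Estimate for cyclotomic points]\label{prop:cyclotomic}
The probability that $F$ has a cyclotomic bad point is $O(d^{-1/20})$.
\end{proposition}

\begin{proof}
Every cyclotomic point is the reduction of a nonzero vector $\alpha$, with entries zero or $\ell$th roots of unity, at a prime $\fp$ of $\cO=\Z[e^{2\pi i/\ell}]$. Here $\ell\le\ell_0$, and $\fp$ has characteristic $p>d^{1/10}$. There are $O(\ell_0^{n+1})$ pairs $(\ell,\alpha)$. Fix one, and choose $k$ with $\alpha_k\ne0$.

For $\beta\in\{0,\ldots,m\}^n$, put
\[
 Q_\beta=\prod_{i:\,\alpha_i=0}z_i^{\beta_i}\ \prod_{i:\,\alpha_i\ne0}\ \prod_{0\le j<\beta_i}\bigl(1-z_i^{2^j\ell}\bigr).
\]
This polynomial has at most $2^{mn}$ nonzero coefficients, all equal to $\pm1$, and degree less than $\ell'=2^m\ell$ in each variable. Moreover, $Q_\beta(\alpha+u)$ is $u^\beta$ times a polynomial whose constant term $c_\beta$ is a unit in $\cO[1/(2\ell)]$.

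Partition the integers in $[0,s\lceil\sqrt d\rceil)$ into $s$ sets $J_\beta$ of equal cardinality. The patterns $z_k^{j\ell'}Q_\beta$, for $j\in J_\beta$, have degree at most $d$ and pairwise disjoint supports. Fix distinct $t_0,t_1$ in the support of $\nu$. On the support of a pattern, consider the assignment that puts $t_1$ at its positive terms and $t_0$ at its negative terms, and also the reverse assignment. They differ by $t_1-t_0$ times the pattern, and each has probability at least $\sigma'=\sigma^{2^{mn}}$. We may thus declare each pattern active with probability $2\sigma'$, independently, and let an active pattern choose between the two assignments by a fair coin.

Condition on the active set and on all coefficients outside the active patterns. Then
\[
 F=F_*+(t_1-t_0)\sum_\beta Q_\beta S_\beta,\qquad
 S_\beta=\sum_{j\in J_\beta\text{ active}}\varepsilon_jz_k^{j\ell'},
\]
where $F_*$ is fixed and the $\varepsilon_j$ are independent and uniform on $\{0,1\}$. By Chebyshev's inequality, outside an event of probability $O(d^{-1/2})$ each $J_\beta$ has at least $\sigma'\sqrt d$ active indices. Assume this. The integer $S_\beta(\alpha)=\sum\varepsilon_j$ is binomial, so it takes any given value with probability $O(d^{-1/4})$. By unimodality, it lies in a given class modulo $p>d^{1/10}$ with probability at most $1/p+O(d^{-1/4})=O(d^{-1/10})$. The coordinates of $y=\tau_\alpha F\in\cO^s$ have the triangular form
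\begin{equation}\label{eq:tower}
 y_\beta=(t_1-t_0)c_\beta S_\beta(\alpha)+\Psi_\beta\bigl(S_{\beta'}:\beta'<\beta\bigr).
\end{equation}
The diagonal coefficients are nonzero modulo every prime $\fp$ under consideration.

If the reduction of $\alpha$ at $\fp$ is bad, then $(\alpha,y)\bmod\fp$ satisfies a system in $\mathcal T$. Fix the system and two of its indices $\beta<\beta'$; this uses $c\ge2$. Put $\Theta=G_\beta(\alpha,y)\in\cO$. Then $\Theta\in\fp$, and the leading coefficient of $G_\beta$ is nonzero at $(\alpha,y)$. Conditioning on the blocks before $S_\beta$ and using \eqref{eq:tower}, we see that the event that $\Theta=0$ with nonzero leading coefficient has probability $O(d^{-1/4})$.

Next condition on the blocks before $S_{\beta'}$, which determine $\Theta$, and suppose that $\Theta\ne0$. All conjugates of $\Theta$ have modulus at most $d^C$, so $\Theta$ has $O(\ell\log d)$ prime divisors. For each of them, satisfaction of the equation $G_{\beta'}$ with nonzero leading coefficient confines $S_{\beta'}(\alpha)$ to $O(1)$ classes modulo $p$. The pair $(\ell,\alpha)$ therefore contributes $O(\ell d^{-1/10}\log d)$ in all. The total is $O(\ell_0^{n+2}d^{-1/10}\log d)=O(d^{-1/20})$.
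\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c=\delta+1$. Lemma~\ref{lem:triangular} gives $\mu_x\le Cq_x^{-\delta-1}$, and $\mu_x<1$ because $Z_x$ contains no unit. Hence the product converges to a positive number.

On each of the $n+1$ charts, Lemma~\ref{lem:count} shows that the finitely many components of the closure of $U$ satisfy the hypotheses of Theorem~\ref{thm:free}. Together with Proposition~\ref{prop:cyclotomic}, this shows that the probability of a bad point that is free or cyclotomic in some chart is $O(d^{-1/20})$. By Lemma~\ref{lem:trichotomy}, every other closed point is tame or a vertex. Apply Proposition~\ref{prop:tame}, taking for $\Omega_x$ the inverse image of $Z_x(\kappa(x))$ in $A_x$. Averaging over the values of the vertex coefficients for which no vertex is bad gives the result.
\end{proof}

\section{Regularity, consequences, and context}\label{sec:consequences}

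\begin{proof}[Proof of Theorem~\ref{thm:regular}]
Take $m=1$ and let $Z$ be the zero section, so that $c=r+1\ge2$. Every point with $f\in\fm_x^2$ is bad for $Z$. The cyclotomic ones are covered by Proposition~\ref{prop:cyclotomic}.

Let $\log p\le d^{\theta/2}$, and let $Y_0$ be as in Lemma~\ref{lem:count}. Lemma~\ref{lem:bezout}, applied to the constant polynomial $p$, shows that the components $Y$ of $Y_0\cap V(p)$ satisfy $\sum w(Y)\le C(1+\log p)\le d$. Lemma~\ref{lem:count} gives $\phi_Y(L)\le dL^{c-1}$. By Theorem~\ref{thm:free}, a free bad point occurs in one of these characteristics with probability
\[
 O\bigl(d\exp(d^{\theta/2}-\epsilon_1T)\bigr)=O(d^{-1}).
\]

Here $A_x=\cO_{\cX,x}/\fm_x^2$ has $q_x^{r+2}$ elements. Apply Proposition~\ref{prop:tame} with $\Omega_x=\{0\}$ in the stated range of characteristics and $\Omega_x=\varnothing$ outside it. By \eqref{eq:rankin}, the resulting product is $\zeta_{\cX^\circ}(r+2)^{-1}+O(d^{-1/40})$. Finally, the vertex coefficients take finitely many values, independently of $d$. For large $d$, any value that fails at some vertex therefore fails at a vertex in the stated range. Lemma~\ref{lem:trichotomy} and averaging complete the proof.
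\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nodal}]
Let $Z\subseteq J^2$ consist of the jets whose constant and linear parts vanish and whose quadratic part is singular. This set is closed and stable under units. Nonsingular quadratic forms exist in every characteristic, so $Z$ has codimension $r+2=\delta+1$. Since $\mu_x=\varepsilon_r(q_x)q_x^{-r-1}$, Theorem~\ref{thm:main} gives (i).

A plane curve of degree $d\ge4$ is connected and has ample dualizing sheaf, so it is stable exactly when it is nodal. The form $au_1^2+bu_1u_2+cu_2^2$ is singular exactly when $b^2=4ac$, and this equation has $q^2$ solutions over $\F_q$. Thus $\mu_x=q_x^{-4}$. After removal of the three vertices, the fiber $\Pj^2_{\F_p}$ contributes
\[
 \frac{(1-p^{-2})(1-p^{-3})}{(1-p^{-4})^2}.
\]
The product over all $p$ is $\zeta(4)^2/(\zeta(2)\zeta(3))$, and the factor at $2$ is $56/75$. This gives the first limit in (ii). For coefficients in $\{0,1\}$, a coordinate point is bad at some prime exactly when its constant and linear coefficients vanish and $b^2-4ac\ne1$. The probability of this is $\frac18\cdot\frac58$. The three coordinate points involve disjoint coefficients, so $v=(59/64)^3$.

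For (iii), suppose that the singular locus of a fiber contains an integral curve. At a smooth closed point of this curve, choose formal coordinates on the fiber in which the curve is the first axis. The local equation of $f$ and its first derivatives vanish along this axis. Hence the quadratic part does not involve the first coordinate, and the point is bad. These points have unbounded degree, so one of them is free by Lemma~\ref{lem:trichotomy}. Theorem~\ref{thm:free} and Lemma~\ref{lem:count} bound the probability by $O(e^{-\epsilon_1T})$.
\end{proof}

\subsection{Further consequences, comparisons, and limitations}

\subsubsection{Irreducibility modulo every prime}

Let $n\ge3$. A factorization of $f$ over $\overline\F_p$ produces a singular locus of dimension at least $n-2$. By Corollary~\ref{cor:nodal}(iii), with probability $1-O(\exp(-d^{\theta/2}))$ the form $f$ is absolutely irreducible modulo every prime not dividing $\gamma$.

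\subsubsection{Nonuniform coefficients over a finite field}

Take $R_0=\F_p$, $m=1$, and $Z=0$ in Theorem~\ref{thm:main}. For every coefficient law that is nonconstant modulo $p$, the section $H_f\cap\cX$ is smooth of dimension $r-1$ with probability $v_Z\,\zeta_{\cX^\circ}(r+1)^{-1}+O(d^{-1/40})$. Poonen's density thus depends on the law only through the vertices.

\subsubsection{Comparison with the usual decoupling arguments}

Ekedahl's sieve eliminates one coefficient, lists the primes dividing the resulting integer, and then lets that coefficient vary. A coefficient with two possible values is not enough for the last step. We use this argument only at cyclotomic points, where \eqref{eq:tower} supplies variables with a growing range. Poonen's decoupling by $p$th powers, adapted to sign coefficients in \cite{OS}, requires $p$ to be small compared with $d$. Proposition~\ref{prop:step} does not separate the equations of $Z$ from one another. It uses only their codimension, and it treats horizontal and vertical subschemes in the same way.

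\subsubsection{Inputs and limitations}

Apart from standard algebraic geometry, the proofs use the height inequality quoted in Lemma~\ref{lem:bezout} and the theorem of Blanksby and Montgomery. The exponents $1/40$ and $\theta$ have not been optimized. The recursion needs the codimension to exceed the absolute dimension. For this reason it says nothing about whether the total space is regular at a node of very large characteristic. Conditions relating several distinct points are not considered.

\subsubsection{Earlier work}\label{sec:previous}

The closest results in the large degree model are those of Ono and Swaminathan \cite{OS}, which include an exponential bound for a positive-dimensional singular locus of the generic fiber. For forms uniform modulo $p$, Zhang and Yang \cite{ZY} bound the probability of such a locus by $C(d+1)^{r+1}p^{-\lceil d/2\rceil}$, proving Poonen's Conjecture~5.2. Corollary~\ref{cor:nodal}(iii) is a counterpart for bounded coefficients and all primes together. The tower \eqref{eq:tower} adapts their normal Taylor blocks. Their recursion, like ours, lowers the dimension by one slice while keeping independent coefficients in reserve; their slices are random Frobenius orbits. Charles \cite{Charles} and Wang \cite{Wang} let $d$ grow with coefficients of exponential size. They obtain, respectively, irreducibility and regularity at the primes $p\le e^{\varepsilon d}$.

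Several other devices are borrowed. The use of Kronecker-type bounds to separate equidistributed points from roots of unity is due to Konyagin \cite{Konyagin} and was developed by Breuillard and Varj\'u \cite{BV}. The spanning argument for monomials is Poonen's \cite[Lemma~2.1]{Poonen04}. Proposition~\ref{prop:diffuse} uses the decoupling of Costello, Tao, and Vu \cite{CTV}; intersections of a variety with its translates are used in this way by Grebennikov and Kwan \cite{GK}. Siegel lemmas on varieties are a standard part of the polynomial method; see Walsh \cite{Walsh}. The union bound over slices in Proposition~\ref{prop:step} is the counting argument known in learning theory as Occam's razor \cite{BEHW}.

\subsubsection*{Conclusion}

A codimension larger than $\dim\cX$ makes the Euler product converge. The same inequality allows the bad points of many perturbations of $f$ to be placed on one hypersurface taken from a short list. This eliminates the free points in all characteristics at once. The remaining points are controlled by equidistribution and by the Taylor tower, and \eqref{eq:problem} follows for every Taylor condition of that codimension.

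\end{document}
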